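\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\cov}{\widetilde{M}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{An ergodic Return Theorem for billiard languages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The return sets of a uniformly recurrent language generate the free group exactly when every finite transitive action of that group yields a minimal skew product. We prove the measure-theoretic counterpart of this property for billiard languages in every dimension: each ergodic action of the free group yields an ergodic skew product in almost every direction. In particular, the prefixes of almost every hypercubic billiard word are equidistributed in every finite quotient of the free group. These results come from a description of all eigenfunctions of the straight-line flow on a complex of Euclidean polytopes, twisted by an arbitrary action of its fundamental group. It also follows that billiards in rational polytopes are ergodic in almost every direction, and that the billiard in a polytope is weakly mixing if and only if its reflection group is infinite and irreducible.
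\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

The Return Theorem of Berthé et al.\ \cite{BDD} states that every return set of a uniformly recurrent tree set is a basis of the free group $F(A)$. Goulet-Ouellet \cite{GO} proved that the return sets still generate $F(A)$ when the language is only suffix-connected and the empty word has a connected extension graph. This conclusion has a dynamical meaning. Let $X$ be the shift space of the language, with shift map $S$, and let $F(A)$ act on the right on a set $Z$. The \emph{skew product} is the map
\begin{equation*}
    T\colon X\times Z\to X\times Z,\qquad T(x,z)=(Sx,\ z\cdot x(0)).
\end{equation*}
Its $n$-th iterate applies the prefix $x[0:n)$ to $z$. The return sets generate $F(A)$ if and only if $T$ is minimal for every finite transitive action \cite{BGNPP,GGLS}.

The theorems above therefore say that the prefixes of $x$ reach every point of $Z$. For applications, such as the density of group languages \cite{BGNPP}, one needs to know how often they do so, and this depends on the ergodicity of $T$. Extension graphs do not settle that question. Veech \cite{Veech69} found codings of rotations by three intervals, which are tree sets, with a two-point skew product that is minimal but not ergodic.

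We answer the question for almost every \emph{billiard language}. Let $A=\{1,\dots,d\}$ with $d\geq2$, and let $v\in(0,\infty)^d$ have rationally independent coordinates. Follow a line of direction $v$, and write the letter $a$ each time its $a$-th coordinate is an integer. The factors of the resulting words form a language $L_v$, whose shift space $X_v$ has a unique invariant probability measure $\mu_v$. For $d=2$ these are the Sturmian languages. For larger $d$ the complexity typically has order $n^{d-1}$ \cite{AMST,Baryshnikov}, so methods that rely on linear complexity do not apply. We check in Section~\ref{s:languages} that $L_v$ is connected, so that its return sets generate $F(A)$. The ergodic statement is the following.

\begin{theorem}\label{t:words}
    Let $F(A)$ act ergodically on a standard probability space $(Z,\nu)$, preserving $\nu$. For almost every direction $v$, the skew product on $X_v\times Z$ is ergodic with respect to $\mu_v\times\nu$.
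\end{theorem}

Thus billiard words, which have zero entropy, can replace the independent letters in Kakutani's random ergodic theorem \cite{Kakutani}. For compact groups, we obtain a statement about every word of $X_v$. Here $\mu_v(w)$ denotes the frequency of the factor $w$.

\begin{corollary}\label{c:equi}
    Let $G$ be a compact metrizable group and $\rho\colon F(A)\to G$ a morphism with dense image. For almost every $v$, all $x\in X_v$, all $w\in L_v$ and all continuous $\varphi\colon G\to\mathbb{C}$,
    \begin{equation*}
        \lim_{N\to\infty}\frac1N\sum_{\substack{0\leq n<N\\ x[n:n+|w|)=w}}\varphi\bigl(\rho(x[0:n))\bigr)=\mu_v(w)\int_G\varphi(g)\,dg.
    \end{equation*}
    A single set of directions of full measure works for all finite $G$ and all surjective $\rho$.
\end{corollary}

For $d=2$ and finite $G$, this holds in every irrational direction, by theorems of Gutkin and Veech on square-tiled surfaces \cite{Gutkin,Veech89}. For $d=3$ and finite $G$, it amounts to the equidistribution of geodesics in polycube manifolds, which Beck, Chen and Yang established for special families \cite{BCY}.

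Theorem~\ref{t:words} is the case of the cube in a general result. A \emph{flat complex} $M$ is obtained from finitely many compact convex polytopes of dimension $d\geq2$ by gluing their facets in pairs by isometries. Removing the faces of codimension at least~2 leaves a flat manifold $M^\circ$, which we assume to be connected. Its fundamental group $F$ is the free group of the dual graph. The group $F$ acts on the universal cover $\cov$ of $M^\circ$, and by holonomy on the sphere $\sph$ of directions. Given a measure-preserving action of $F$ on a standard probability space $Z$, the space
\begin{equation*}
    \Omega=F\backslash(\cov\times\sph\times Z)
\end{equation*}
carries a natural probability measure, which is preserved by the straight-line flow $\Phi_t(y,v,z)=(y+tv,v,z)$. Our main result determines the eigenfunctions of this flow.

\begin{theorem}\label{t:main}
    Let $\lambda\in\rr$, and let $f\in L^2(\Omega)$ be a non-zero function such that $f\circ\Phi_t=e^{i\lambda t}f$ for all $t$. Then $\lambda=0$, and $f(y,v,z)$ is almost everywhere equal to an $F$-invariant function of $(v,z)$.
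\end{theorem}

This is of interest even when $Z$ is a point. By a \emph{polytope}, we mean a finite union of $d$-simplices of $\rr^d$ with connected interior. Its \emph{reflection group} is the subgroup of $O(d)$ generated by the reflections in the linear hyperplanes parallel to its facets.

\begin{corollary}\label{c:billiard}
    Let $P\subseteq\rr^d$ be a polytope with reflection group $\Gamma$, where $d\geq2$.
    \begin{enumerate}
        \item If $\Gamma$ is infinite and irreducible, then the billiard flow on $P\times\sph$ is weakly mixing. Otherwise, it is not ergodic.
        \item If $\Gamma$ is finite, then the billiard flow on $P\times\Gamma v$ is ergodic for almost every $v\in\sph$.
    \end{enumerate}
\end{corollary}

For $d=2$, Part~(2) is due to Kerckhoff, Masur and Smillie \cite{KMS}, who proved unique ergodicity. The conclusion of Part~(1) was obtained for a residual set of polygons by Chaika and Forni \cite{CF}, following results on ergodicity in \cite{KMS,Vorobets}. The author also recalls a 2026 announcement by OpenAI of ergodicity and weak mixing for irrational triangles, using angular Fourier coefficients, but could not verify that reference or compare the arguments. No priority is therefore claimed for the planar case of Corollary~\ref{c:billiard}. To our knowledge, the results in dimension $d\geq3$ and those for general actions on $Z$ are new.

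The proof has two parts. The first is an inequality in the spirit of the velocity averaging lemmas of \cite{GLPS}. We derive it from the Fourier calculus of Guillemin and Kazhdan \cite{GK}, which was adapted to flat surfaces by Forni \cite{Forni} and by Forni and Moll \cite{FM}. It controls each Fourier component of a function by the product of two derivatives, one along the flow and one across it, provided that the function vanishes near the singularities. The second part approximates an eigenfunction by functions for which this product tends to~0. It uses a logarithmic cutoff in a metric rescaled as in the Teichmüller flow.

Section~\ref{s:languages} deals with billiard languages, and Section~\ref{s:flat} sets up the calculus on flat complexes. The inequality is proved in Section~\ref{s:averaging} and the approximation in Section~\ref{s:cutoff}. Section~\ref{s:main} combines them to prove Theorem~\ref{t:main}, and Section~\ref{s:cor} derives the other statements. Section~\ref{s:conclusion} describes what remains open.

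\section{Billiard languages}
\label{s:languages}

Fix $v\in(0,\infty)^d$ with rationally independent coordinates. A line of direction $v$ is \emph{regular} if none of its points has two integer coordinates. Each regular line spells a two-sided infinite word. The language $L_v$ consists of the finite factors of these words, and $X_v\subseteq A^\zz$ is the corresponding shift space.

Let $B$ be the set of points of $\rr^d/\zz^d$ with exactly one coordinate equal to~0. It is a cross-section of the linear flow of direction $v$, and the first return map preserves the flux measure on $B$. The occurrences of a word $w\in L_v$ correspond to the visits to a non-empty open polyhedral subset of $B$. By Weyl's equidistribution theorem, they have a positive frequency, uniformly over all regular lines. Hence $X_v$ is minimal and uniquely ergodic, and $\mu_v$ is the image of the normalized flux measure under the coding map.

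The \emph{extension graph} of $w\in L_v$ is the bipartite graph on the letters $a$ with $aw\in L_v$ and the letters $b$ with $wb\in L_v$, in which $a$ and $b$ are adjacent if $awb\in L_v$. The next observation places billiard languages within the scope of \cite{BDD,GO}.

\begin{proposition}\label{p:connected}
    Every word of $L_v$, including the empty word, has a connected extension graph. Consequently, every return set of $L_v$ generates $F(A)$.
\end{proposition}

\begin{proof}
    Let $(e_a)_{a\in A}$ be the standard basis. A word $w\in L_v$ of length $n$ determines open cubes $K_0=(0,1)^d$ and $K_{j+1}=K_j+e_{w(j)}$, for $j<n$. The lines of direction $v$ that meet all these cubes form a convex open subset $C$ of $\rr^d/\rr v$. Let $C_a$ and $C^b$ be the open subsets of $C$ formed by the lines that also meet $K_0-e_a$ and $K_n+e_b$, respectively. The sets $C_a$ are pairwise disjoint, and so are the sets $C^b$. Since regular lines are dense, the extension graph of $w$ is the intersection graph of the non-empty sets among these.

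    A line of $C$ that lies in none of these sets enters $K_0$ at a point with two integer coordinates, of indices $i,j$, and leaves $K_n$ at a point with two integer coordinates, of indices $k,l$. We have $\{i,j\}\neq\{k,l\}$, because $v_i/v_j$ is irrational. The linear forms $y_i/v_i-y_j/v_j$ and $y_k/v_k-y_l/v_l$ on $\rr^d/\rr v$ are then independent, and each takes one of finitely many values on our line. So the union of the sets $C_a$ and $C^b$ misses only a part of $C$ contained in finitely many affine subspaces of codimension~2. This union is connected, and hence so is the intersection graph. The last assertion follows from \cite[Corollary~1.2]{GO}.
\end{proof}

The next example shows that the exceptional directions in Corollary~\ref{c:equi} must depend on $\rho$.

\begin{example}\label{e:circle}
    Given $v$, choose a small $s>0$ such that $sv_2$ is irrational. Define $\rho\colon F(A)\to\rr/\zz$ by $\rho(1)=sv_2$, $\rho(2)=-sv_1$ and $\rho(a)=0$ for $a>2$. The image of $\rho$ is dense. However, a segment of duration $t$ spells the letter $a$ a number of times that differs from $tv_a$ by at most~1. Hence $\rho(L_v)$ stays within distance $s(v_1+v_2)$ of~0.
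\end{example}

\section{Flat complexes}
\label{s:flat}

From now on, we fix a flat complex $M$ and an action of $F$ on $Z$. The polytopes forming $M$ are its \emph{cells}, and $\Sigma=M\setminus M^\circ$ is its \emph{singular set}. Let $D\colon\cov\to\rr^d$ be a developing map. It identifies each tangent space of $\cov$ with $\rr^d$, and $F$ acts on tangent vectors through a morphism $F\to O(d)$.

For $y\in\cov$ and $w\in\rr^d$, we write $y+w$ for the endpoint of the straight segment with origin $y$ and displacement $w$. It is defined unless the projection of that segment runs into $\Sigma$, and the set of pairs $(y,w)$ for which it is defined is open. Suppose that $y+w$ is defined for all $w$ in a convex open set $K\ni0$. Since $\cov$ is flat, $w\mapsto y+w$ is then a local isometry on $K$, and
\begin{equation}\label{e:add}
    (y+w)+w'=y+(w+w')\qquad\text{whenever } w,\ w+w'\in K.
\end{equation}

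Given a norm $N$ on $\rr^d$, let
\begin{equation*}
    R_N(y)=\sup\{r : y+w \text{ is defined whenever } N(w)<r\}.
\end{equation*}
By \eqref{e:add}, we have $R_N(y+w)\geq R_N(y)-N(w)$ whenever $N(w)<R_N(y)$. So $R_N$ is locally 1-Lipschitz with respect to $N$. For the Euclidean norm, we write $\delta$ instead of $R_N$. This function is $F$-invariant, and we also view it as a function on $M^\circ$.

\begin{lemma}\label{l:volume}
    For every $c>0$, the set $\{\delta\geq c\}$ is compact in $M^\circ$. There is a constant $C_0$ such that, for every $c>0$, the set $\{\delta<c\}$ has normalized volume at most $C_0c^2$.
\end{lemma}

\begin{proof}
    Call \emph{skeleton} of a cell the union of its faces of codimension~2. A point at distance less than $c$ from the skeleton of its cell satisfies $\delta<c$, which gives the first assertion.

    Conversely, let $y$ be interior to a cell $P$, with $\delta(y)<c$. Some segment of length less than $c$ leads from $y$ to $\Sigma$. Either it reaches the skeleton of $P$ directly, or it crosses a facet $E$ at a point $y'$, and then reaches another facet of the next cell. In a convex polytope, the distance from a point of $E$ to the relative boundary of $E$ is at most a constant times its distance to the other facets. So in the second case, $y'$ is at distance $O(c)$ from the skeleton of $P$. In both cases, $y$ lies in an $O(c)$-neighbourhood of that skeleton, which has volume $O(c^2)$.
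\end{proof}

It is convenient to record a second direction. Let $V$ be the space of orthonormal pairs $(v,e)$ in $\rr^d$, with its $O(d)$-invariant probability measure, and put
\begin{equation*}
    Q=F\backslash(\cov\times V\times Z).
\end{equation*}
We give $Q$ the probability measure $m$ which is locally proportional to the product measure. Functions on $Q$ are written as $F$-invariant functions of $(y,v,e,z)$, and functions on $\Omega$ are those that do not depend on $e$. The notations $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(Q,m)$. Almost every trajectory avoids $\Sigma$, and the flow $\Phi_t(y,v,e,z)=(y+tv,v,e,z)$ preserves $m$.

The gradient $\nabla$ is always taken with respect to $y$, in the weak sense, with $(v,e,z)$ as parameters. The two operators
\begin{equation*}
    X=v\cdot\nabla,\qquad Y=e\cdot\nabla
\end{equation*}
commute with $F$ and with each other. No regularity in $(v,e,z)$ will be needed.

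Fix a smooth radial probability density $\kappa$ supported in the open unit ball of $\rr^d$. For $f\in L^2(Q)$ and $c>0$, we define a function on $\{\delta>c\}\subseteq Q$ by
\begin{equation*}
    J_cf(y,v,e,z)=\int f(y+cw,v,e,z)\,\kappa(w)\,dw.
\end{equation*}
By \eqref{e:add}, this is locally an ordinary convolution. Thus $J_cf$ is smooth in $y$, and $J_c$ commutes with $X$ and $Y$ on $\{\delta>c\}$.

\begin{lemma}\label{l:smooth}
    For every $f\in L^2(Q)$, as $c\to0$,
    \begin{equation*}
        \|\ind_{\{\delta>c\}}(J_cf-f)\|\to0\qquad\text{and}\qquad c\,\|\ind_{\{\delta>c\}}YJ_cf\|\to0.
    \end{equation*}
\end{lemma}

\begin{proof}
    Both $|J_cf|^2$ and $|cYJ_cf|^2$ are pointwise at most a constant times
    \begin{equation*}
        \int_{|w|<1}|f(y+cw,v,e,z)|^2\,dw.
    \end{equation*}
    The map $(y,w)\mapsto(y+cw,w)$ is injective and volume-preserving on its domain, and it commutes with $F$. So the integral of this expression over $\{\delta>c\}$ is $O(\|f\|^2)$, and the two operators in the statement are bounded uniformly in $c$. It therefore suffices to treat a set of functions with dense span. We take those supported over a small ball of $M^\circ$, and equal there to $a(y)b(v,e,z)$ with $a$ smooth and compactly supported and $b$ bounded. For such a function, $J_cf\to f$ uniformly and $YJ_cf$ stays bounded.
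\end{proof}

\begin{definition}
    A bounded measurable function on $Q$ is \emph{admissible} if it is locally Lipschitz in $y$, has a bounded gradient, and vanishes on $\{\delta<c\}$ for some $c>0$.
\end{definition}

\begin{lemma}\label{l:parts}
    The operators $X$ and $Y$ are skew-symmetric on admissible functions. If $h$ is admissible, then $\langle Xh,Yh\rangle$ is real.
\end{lemma}

\begin{proof}
    An admissible function is supported over a compact subset of $M^\circ$, by Lemma~\ref{l:volume}. Using a partition of unity on $M^\circ$, we see that its derivatives along $X$ and $Y$ have integral~0. Applying this to products gives skew-symmetry.

    For small $c$, the function $k=J_ch$, extended by~0, is admissible, and so are $Xk$ and $Yk$. Hence
    \begin{equation*}
        \langle Xk,Yk\rangle=-\langle YXk,k\rangle=-\langle XYk,k\rangle=\langle Yk,Xk\rangle.
    \end{equation*}
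    As $c\to0$, Lemma~\ref{l:smooth} shows that $Xk=J_cXh\to Xh$ and $Yk=J_cYh\to Yh$.
\end{proof}

\section{Averaging over directions}
\label{s:averaging}

The circle acts on $V$ by
\begin{equation*}
    U_\theta(v,e)=(v\cos\theta+e\sin\theta,\ -v\sin\theta+e\cos\theta).
\end{equation*}
This action commutes with $O(d)$, so it induces a measure-preserving action on $Q$. Every $h\in L^2(Q)$ is the orthogonal sum of its \emph{Fourier components}
\begin{equation*}
    h_n=\frac1{2\pi}\int_0^{2\pi}e^{-in\theta}\,h\circ U_\theta\,d\theta\qquad(n\in\zz).
\end{equation*}
If $h$ is admissible, then so is each $h_n$. Let us put
\begin{equation*}
    \eta_\pm=\tfrac12(X\mp iY)=\tfrac12(v\mp ie)\cdot\nabla.
\end{equation*}
The rotation $U_\theta$ fixes $y$ and multiplies $v\mp ie$ by $e^{\pm i\theta}$. Therefore
\begin{equation}\label{e:shift}
    (\eta_\pm h)_n=\eta_\pm h_{n\mp1}.
\end{equation}

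The following inequality is the first half of the proof of Theorem~\ref{t:main}.

\begin{proposition}\label{p:averaging}
    Let $h$ be admissible and $\lambda\in\rr$. For every $n\in\zz$,
    \begin{equation*}
        \|Xh_n\|^2+\|Yh_n\|^2\leq\lambda^2\|h_n\|^2+4\,\|(X-i\lambda)h\|\,\|Yh\|.
    \end{equation*}
\end{proposition}

\begin{proof}
    Since $\langle Xh_n,Yh_n\rangle$ is real by Lemma~\ref{l:parts}, we may put
    \begin{equation*}
        E_n=\|\eta_+h_n\|^2=\|\eta_-h_n\|^2=\tfrac14\bigl(\|Xh_n\|^2+\|Yh_n\|^2\bigr).
    \end{equation*}
    By \eqref{e:shift}, we have $\sum_nE_n=\|\eta_+h\|^2<\infty$. Let $g=(X-i\lambda)h$ and $k=-iYh$. As $X=\eta_++\eta_-$ and $-iY=\eta_+-\eta_-$, we have
    \begin{equation*}
        g_n+i\lambda h_n=\eta_+h_{n-1}+\eta_-h_{n+1},\qquad k_n=\eta_+h_{n-1}-\eta_-h_{n+1}.
    \end{equation*}
    Taking the real part of the inner product of these two identities gives
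    \begin{equation*}
        E_{n-1}-E_{n+1}=\re\langle g_n,k_n\rangle+\re\langle i\lambda h_n,k_n\rangle.
    \end{equation*}

    Let $b_n=\re\langle i\lambda h_n,\eta_+h_{n-1}\rangle$. By Lemma~\ref{l:parts}, the adjoint of $\eta_-$ on admissible functions is $-\eta_+$. Thus
    \begin{equation*}
        \re\langle i\lambda h_n,\eta_-h_{n+1}\rangle=-\re\langle i\lambda\eta_+h_n,h_{n+1}\rangle=\re\langle\eta_+h_n,i\lambda h_{n+1}\rangle=b_{n+1},
    \end{equation*}
    and consequently
    \begin{equation*}
        E_{n-1}-E_{n+1}=\re\langle g_n,k_n\rangle+b_n-b_{n+1}.
    \end{equation*}
    Both $E_n$ and $b_n$ tend to~0 as $n\to\infty$. Summing from $n$ to infinity and applying the Cauchy--Schwarz inequality, we get
    \begin{equation*}
        E_{n-1}+E_n\leq b_n+\|g\|\,\|k\|.
    \end{equation*}
    Finally, $b_n\leq|\lambda|\,\|h_n\|\,E_{n-1}^{1/2}\leq E_{n-1}+\frac14\lambda^2\|h_n\|^2$. Cancelling $E_{n-1}$ and multiplying by~4 gives the result.
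\end{proof}

\section{Cutting off the singularities}
\label{s:cutoff}

An eigenfunction need not be admissible, so it has to be smoothed and cut off near $\Sigma$. The product in Proposition~\ref{p:averaging} is unchanged when one derivative is multiplied by $\varepsilon$ and the other by $1/\varepsilon$. We may therefore cut off in a metric adapted to long and thin tubes. For $0<\varepsilon\leq1$ and $v\in\sph$, consider the norm
\begin{equation*}
    N_v(tv+u)=\max\bigl(\varepsilon|t|,\ |u|/\varepsilon\bigr)\qquad(t\in\rr,\ u\perp v),
\end{equation*}
and let $R(y,v)=R_{N_v}(y)$. This function is $F$-invariant and lower semicontinuous, so it defines a measurable function on $Q$.

\begin{lemma}\label{l:tubes}
    The function $R$ has the following properties.
    \begin{enumerate}
        \item $\delta\geq\varepsilon R$.
        \item $R$ is locally Lipschitz in $y$, with $|\nabla R|\leq1/\varepsilon$ and $|XR|\leq\varepsilon$.
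        \item For every $r>0$, we have $m\{R\leq r\}\leq8C_0r^2$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    We have $N_v(w)\leq|w|/\varepsilon$ and $N_v(v)=\varepsilon$. Parts (1) and (2) follow, since $R(\cdot,v)$ is locally 1-Lipschitz with respect to $N_v$.

    For Part~(3), it suffices to bound $m\{R<r\}$. Suppose that $R(y,v)<r$ and that the trajectory of $(y,v)$ is defined at all times. There is a vector $w=tv+u$, with $u\perp v$ and $N_v(w)=R(y,v)$, for which $y+w$ is undefined. Indeed, otherwise the open domain of $w\mapsto y+w$ would contain the closed ball of radius $R(y,v)$, and hence a larger ball.

    For $0<s<1$, the vectors $sw$ and $stv$ lie in the open ball of radius $R(y,v)$. By \eqref{e:add}, the points $y+stv$ and $y+sw$ are joined by a segment of length at most $|u|$. Moreover $\delta(y+sw)\leq(1-s)|w|$, because $y+w$ is undefined. Letting $s\to1$, we obtain
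    \begin{equation*}
        \delta(y+tv)\leq|u|<r\varepsilon,\qquad\text{where } |t|<r/\varepsilon.
    \end{equation*}
    Hence the trajectory stays in $\{\delta<2r\varepsilon\}$ during a time interval of length $2r\varepsilon$, which is contained in $[-2r/\varepsilon,2r/\varepsilon]$. Since $m$ is invariant, Fubini's theorem and Lemma~\ref{l:volume} give
    \begin{equation*}
        2r\varepsilon\cdot m\{R<r\}\leq\frac{4r}{\varepsilon}\cdot m\{\delta<2r\varepsilon\}\leq16\,C_0r^3\varepsilon.\qedhere
    \end{equation*}
\end{proof}

The bound in Part~(3) is quadratic in $r$ and independent of $\varepsilon$. These two features are what a logarithmic cutoff requires.

\begin{proposition}\label{p:cutoff}
    Let $f$ be a bounded measurable function on $Q$ such that $Xf=i\lambda f$. There are admissible functions $h^{(j)}$ such that, as $j\to\infty$,
    \begin{equation*}
        \|h^{(j)}-f\|\to0\qquad\text{and}\qquad\|(X-i\lambda)h^{(j)}\|\,\|Yh^{(j)}\|\to0.
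    \end{equation*}
\end{proposition}

\begin{proof}
    We may assume that $|f|\leq1$. Fix $j\geq1$. Let $\chi$ be the continuous function which equals 0 on $[0,4^{-j}]$, equals 1 on $[2^{-j},\infty)$, and is affine in $\log r$ in between. Then $|\chi'|\leq\gamma$, where $\gamma(r)=1/(jr\log2)$ on $[4^{-j},2^{-j}]$ and $\gamma(r)=0$ elsewhere. We split this interval into the $j$ intervals $[2^{-l-1},2^{-l}]$, for $j\leq l<2j$. By Part~(3) of Lemma~\ref{l:tubes},
    \begin{equation}\label{e:capacity}
        \|\gamma(R)\|^2\leq\frac1{(j\log2)^2}\sum_{l=j}^{2j-1}4^{l+1}\cdot8C_0\,4^{-l}=\frac{C_1}{j},
    \end{equation}
    where $C_1$ depends neither on $j$ nor on $\varepsilon$.

    Put $c=4^{-j}\varepsilon/2$ and
    \begin{equation*}
        h=\chi(R)\,J_cf.
    \end{equation*}
    By Part~(1) of Lemma~\ref{l:tubes}, the factor $\chi(R)$ vanishes on $\{\delta<2c\}$. So $h$, extended by~0, is admissible. On $\{\delta>c\}$, we have $|J_cf|\leq1$ and $(X-i\lambda)J_cf=0$. The product rule and Part~(2) of Lemma~\ref{l:tubes} give
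    \begin{align*}
        \|(X-i\lambda)h\|&\leq\varepsilon\,\|\gamma(R)\|,\\
        \|Yh\|&\leq\varepsilon^{-1}\|\gamma(R)\|+\|\ind_{\{\delta>c\}}YJ_cf\|.
    \end{align*}

    For fixed $j$, the ratio $\varepsilon/c$ is constant. By Lemma~\ref{l:smooth}, we may therefore choose $\varepsilon$ so small that
    \begin{equation*}
        \varepsilon\,\|\ind_{\{\delta>c\}}YJ_cf\|\leq1\qquad\text{and}\qquad\|\ind_{\{\delta>c\}}(J_cf-f)\|\leq1/j.
    \end{equation*}
    Let $h^{(j)}$ be the resulting function $h$. By \eqref{e:capacity},
    \begin{equation*}
        \|(X-i\lambda)h^{(j)}\|\,\|Yh^{(j)}\|\leq C_1/j+\sqrt{C_1/j}.
    \end{equation*}
    Moreover, $\|h^{(j)}-f\|\leq1/j+m\{R\leq2^{-j}\}^{1/2}\leq1/j+2^{-j}\sqrt{8C_0}$. Both bounds tend to~0.
\end{proof}

\section{Proof of the main result}
\label{s:main}

Let $f$ be an eigenfunction as in Theorem~\ref{t:main}, viewed as a function on $Q$. The modulus $|f|$ is invariant under the flow. Replacing $f$ with $f\ind_{\{|f|\leq K\}}$ for arbitrarily large $K$, we may assume that $f$ is bounded. The eigenvalue equation, read for small $t$ in small balls of $\cov$, gives $Xf=i\lambda f$ in the weak sense. We proceed in two steps: we first show that $f$ is a plane wave, and then that its frequency is~0.

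\begin{lemma}\label{l:wave}
    There is a bounded measurable function $\psi$ on $\sph\times Z$ such that, almost everywhere,
    \begin{equation*}
        f(y,v,z)=e^{i\lambda\,v\cdot D(y)}\,\psi(v,z).
    \end{equation*}
\end{lemma}

\begin{proof}
    Take the functions $h^{(j)}$ of Proposition~\ref{p:cutoff}, and fix $n\in\zz$. We have $h^{(j)}_n\to f_n$ in $L^2(Q)$. By Proposition~\ref{p:averaging},
    \begin{equation*}
        \limsup_{j\to\infty}\bigl(\|Xh^{(j)}_n\|^2+\|Yh^{(j)}_n\|^2\bigr)\leq\lambda^2\|f_n\|^2.
    \end{equation*}
    By weak compactness, the weak derivatives $Xf_n$ and $Yf_n$ belong to $L^2(Q)$, and
    \begin{equation*}
        2\|\eta_+f_n\|^2+2\|\eta_-f_n\|^2=\|Xf_n\|^2+\|Yf_n\|^2\leq\lambda^2\|f_n\|^2.
    \end{equation*}

    For each choice of sign, the functions $\eta_\pm f_n$ are pairwise orthogonal, by \eqref{e:shift}. So the series $\sum_n\eta_\pm f_n$ converges in $L^2(Q)$, and its sum is the weak derivative $\eta_\pm f$. Summing over $n$, we find
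    \begin{equation*}
        \|Xf\|^2+\|Yf\|^2=2\|\eta_+f\|^2+2\|\eta_-f\|^2\leq\lambda^2\|f\|^2.
    \end{equation*}
    But $\|Xf\|^2=\lambda^2\|f\|^2$, and therefore $Yf=0$.

    Recall that $f$ does not depend on $e$. Thus, for almost every $(v,z)$, the function $f(\cdot,v,z)$ has weak derivative~0 in almost every direction $e\perp v$, and hence in all of them. Together with $Xf=i\lambda f$, this gives $\nabla f=i\lambda fv$. So $e^{-i\lambda v\cdot D}f(\cdot,v,z)$ has weak gradient~0 on the connected manifold $\cov$, and is constant.
\end{proof}

\begin{lemma}\label{l:zero}
    We have $\lambda=0$.
\end{lemma}

\begin{proof}
    By Lemma~\ref{l:wave}, the function $f\circ U_\theta\in L^2(Q)$ depends on $y$ only through the factor $\exp\bigl(i\lambda(v\cos\theta+e\sin\theta)\cdot D(y)\bigr)$. It is therefore an eigenfunction of the flow on $Q$, of frequency $\lambda\cos\theta$. Suppose that $\lambda\neq0$. For $0<\theta<\pi$, the frequencies $\lambda$ and $\lambda\cos\theta$ differ, so $f\circ U_\theta$ is orthogonal to $f$. Since $f\circ U_\theta\to f$ in $L^2(Q)$ as $\theta\to0$, this forces $f=0$, a contradiction.
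\end{proof}

The two lemmas give $f(y,v,z)=\psi(v,z)$. The function $\psi$ is $F$-invariant because $f$ is. This proves Theorem~\ref{t:main}.

\section{Proof of the corollaries}
\label{s:cor}

We will use the ergodic decomposition theorem in the following form. Suppose that the invariant $\sigma$-algebra of a measure-preserving flow on a standard probability space is generated, up to null sets, by an invariant map $\pi$. Then the conditional measure on almost every fibre of $\pi$ is ergodic.

\begin{proof}[Proof of Theorem~\ref{t:words}]
    Let $M$ be the unit cube $K$ with opposite facets glued by translations. Its dual graph is a bouquet of $d$ loops, so $F=F(A)$, and the holonomy is trivial. The cover $\cov$ is a tree of cubes $uK$, for $u\in F(A)$, in which $uaK$ is adjacent to $uK$ in the direction $e_a$. We let $F$ act on $Z$ on the left by $uz=z\cdot u^{-1}$.

    Since this action is ergodic, Theorem~\ref{t:main} shows that every invariant function on $\Omega$ is a function of $v$. Hence, for almost every $v$, the flow of direction $v$ on $F\backslash(\cov\times Z)$ is ergodic. Take such a $v$ with positive and rationally independent coordinates. The first return map to the cross-section $B\times Z$ is then ergodic for the product of the flux measure with $\nu$.

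    A trajectory that starts in $K$ and spells the word $u$ ends in $uK$, and the point $(y,z)$ is identified with $(u^{-1}y,\ z\cdot u)$. So the coding map $B\times Z\to X_v\times Z$ intertwines the first return map with the skew product $T$. It sends the invariant measure to $\mu_v\times\nu$, by Section~\ref{s:languages}. Thus $T$ is a factor of an ergodic system.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:equi}]
    Take $Z=G$ with its Haar measure, and the action $g\cdot u=g\rho(u)$. It is ergodic because $\rho$ has dense image, so $T$ is ergodic for almost every $v$. A theorem of Furstenberg \cite[Theorem~4.21]{EW} states that a continuous compact group extension of a uniquely ergodic homeomorphism is uniquely ergodic as soon as it is ergodic for the product measure. Hence the Birkhoff averages of a continuous function on $X_v\times G$ converge to its integral at every point. We apply this at $(x,1)$ to the product of $\varphi$ with the indicator function of the cylinder of $w$. The last assertion holds because, up to isomorphism, there are countably many pairs $(G,\rho)$ with $G$ finite.
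\end{proof}

For Corollary~\ref{c:billiard}, we need a standard fact about reflections, whose proof we include.

\begin{lemma}\label{l:reflections}
    An infinite irreducible subgroup $\Gamma$ of $O(d)$ generated by reflections is dense in $O(d)$.
\end{lemma}

\begin{proof}
    Let $\Delta$ be the set of unit vectors whose reflections belong to the closure of $\Gamma$. It is closed and $\Gamma$-invariant, so it spans $\rr^d$. It is infinite, since $\Gamma$ acts faithfully on it. If $\alpha,\beta\in\Delta$ make an angle $\theta\in(0,\pi)$, then $\Delta$ contains the orbit of $\alpha$ under the rotation of angle $2\theta$ in their plane. Taking pairs with $\theta\to0$, we see by compactness that $\Delta$ contains a great circle.

    Let $W$ be a subspace of maximal dimension whose unit sphere lies in $\Delta$, so that $\dim W\geq2$. Suppose that some $\beta\in\Delta$ lies neither in $W$ nor in $W^\perp$. For a dense set of unit vectors $\alpha\in W$, the angle between $\alpha$ and $\beta$ is an irrational multiple of $\pi$, and then $\Delta$ contains the great circle through $\alpha$ and $\beta$. These circles are dense in the unit sphere of $W+\rr\beta$, which contradicts maximality. Hence $\Delta\subseteq W\cup W^\perp$, and $W$ is $\Gamma$-invariant. It follows that $W=\rr^d$, so the closure of $\Gamma$ contains all reflections.
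\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:billiard}]
    Triangulate $P$, take two copies, and glue each boundary facet of the triangulation to its twin. This gives a flat complex $M$. The folding map $M\to P$ sends straight lines to billiard trajectories, so the billiard flow is a factor of the flow on $\Omega$, where $Z$ is a point.

    Let $f$ be a non-zero eigenfunction of the billiard flow. By Theorem~\ref{t:main}, its frequency is~0 and its lift is locally independent of the position. The interior of $P$ remains connected when faces of codimension at least~2 are removed. Hence $f(p,v)=\psi(v)$ for some $\psi\in L^2(\sph)$. Invariance at the collisions means that $\psi$ is $\Gamma$-invariant. Conversely, every $\Gamma$-invariant function of $v$ is invariant under the flow.

    If $\Gamma$ is infinite and irreducible, then $\psi$ is $O(d)$-invariant, by Lemma~\ref{l:reflections} and the continuity of the action of $O(d)$ on $L^2(\sph)$. So every eigenfunction is constant, which is weak mixing. If $\Gamma$ is finite or reducible, then there are non-constant $\Gamma$-invariant functions on $\sph$, and the flow is not ergodic. This proves Part~(1). If $\Gamma$ is finite, then the invariant $\sigma$-algebra is generated by the map $(p,v)\mapsto\Gamma v$, and Part~(2) follows from the ergodic decomposition.
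\end{proof}

\section{Conclusion}
\label{s:conclusion}

Our argument averages over directions, so it gives no information about any particular one. Example~\ref{e:circle} shows that exceptional directions are unavoidable for compact groups. For finite groups, Proposition~\ref{p:connected} rules out any topological obstruction, and the question raised for $d=3$ in \cite{BCY} is not settled here.

\begin{question}
    If $G$ is finite and $d\geq3$, does Corollary~\ref{c:equi} hold for every direction with rationally independent coordinates?
\end{question}

In Corollary~\ref{c:equi}, we passed from ergodicity to unique ergodicity by using the underlying torus. No such tool is available for a general polytope.

\begin{question}
    In a polytope with a finite reflection group, is the billiard flow uniquely ergodic in almost every direction?
\end{question}

Finally, suffix-connectedness is a condition on the language alone, whereas our proof uses the geometry of the ambient space. A combinatorial substitute would have to involve frequencies, in view of Veech's examples.

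\begin{question}
    Is there a version of suffix-connectedness, with extension graphs weighted by the frequencies of factors, which implies the ergodicity of all finite transitive skew products and holds for almost every billiard language?
\end{question}

\begin{thebibliography}{99}

\bibitem{AMST} P.~Arnoux, C.~Mauduit, I.~Shiokawa and J.~Tamura, \emph{Complexity of sequences defined by billiard in the cube}, Bull. Soc. Math. France \textbf{122} (1994).

\bibitem{Baryshnikov} Yu.~Baryshnikov, \emph{Complexity of trajectories in rectangular billiards}, Comm. Math. Phys. \textbf{174} (1995).

\bibitem{BCY} J.~Beck, W.~W.~L.~Chen and Y.~Yang, \emph{Uniformity of geodesic flow in non-integrable 3-manifolds}, preprint, 2024.

\bibitem{BDD} V.~Berthé, C.~De Felice, F.~Dolce, J.~Leroy, D.~Perrin, C.~Reutenauer and G.~Rindone, \emph{Acyclic, connected and tree sets}, Monatsh. Math. \textbf{176} (2015).

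\bibitem{BGNPP} V.~Berthé, H.~Goulet-Ouellet, C.-F.~Nyberg-Brodda, D.~Perrin and K.~Petersen, \emph{Density of group languages in shift spaces}, preprint, 2024.

\bibitem{CF} J.~Chaika and G.~Forni, \emph{Weakly mixing polygonal billiards}, preprint, 2020.

\bibitem{EW} M.~Einsiedler and T.~Ward, \emph{Ergodic theory with a view towards number theory}, Graduate Texts in Mathematics 259, Springer, 2011.

\bibitem{Forni} G.~Forni, \emph{Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus}, Ann. of Math. \textbf{146} (1997).

\bibitem{FM} G.~Forni and N.~Moll, \emph{Cohomological equation for geodesic flows on flat surfaces}, preprint, 2025.

\bibitem{GGLS} F.~Gheeraert, H.~Goulet-Ouellet, J.~Leroy and P.~Stas, \emph{Stability properties for subgroups generated by return words}, arXiv:2410.12534.

\bibitem{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame and R.~Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. \textbf{76} (1988).

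\bibitem{GO} H.~Goulet-Ouellet, \emph{Suffix-connected languages}, Theoret. Comput. Sci. \textbf{923} (2022); arXiv:2106.00452.

\bibitem{GK} V.~Guillemin and D.~Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology \textbf{19} (1980).

\bibitem{Gutkin} E.~Gutkin, \emph{Billiards on almost integrable polyhedral surfaces}, Ergodic Theory Dynam. Systems \textbf{4} (1984).

\bibitem{Kakutani} S.~Kakutani, \emph{Random ergodic theorems and Markoff processes with a stable distribution}, Proc. Second Berkeley Symposium on Mathematical Statistics and Probability, 1951.

\bibitem{KMS} S.~Kerckhoff, H.~Masur and J.~Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. \textbf{124} (1986).

\bibitem{Veech69} W.~A.~Veech, \emph{Strict ergodicity in zero dimensional dynamical systems and the Kronecker--Weyl theorem mod 2}, Trans. Amer. Math. Soc. \textbf{140} (1969).

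\bibitem{Veech89} W.~A.~Veech, \emph{Teichmüller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. \textbf{97} (1989).

\bibitem{Vorobets} Ya.~B.~Vorobets, \emph{Ergodicity of billiards in polygons}, Sb. Math. \textbf{188} (1997).

\end{thebibliography}

\end{document}
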